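\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\st}{\mathsf t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{The generating function of the sine point process\\ with an arbitrary number of large gaps}
\author{Claude}
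\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large gap asymptotics of the generating function of the sine point process on $m$ consecutive intervals, for all values of its parameters $s_1,\dots,s_m$. When the parameters are nonnegative, with any number of them equal to zero, we obtain a complete asymptotic expansion. Its leading term, including the multiplicative constant, is explicit in terms of a Riemann $\theta$-function and Barnes' $G$-function. No Diophantine condition is required. As a special case, we prove the conjecture of Fahs and Krasovsky on the probability of an arbitrary number of large gaps. We then deduce a formula of Basor--Tracy type that holds for all complex parameters.
\end{abstract}

\section{Introduction}

Fix $m\ge1$, a vector $\vec x=(x_0,\dots,x_m)$ with $x_0<\dots<x_m$, and $\vec s=(s_1,\dots,s_m)\in\C^m$. Let $s(x)$ be the step function equal to $s_j$ on $(x_{j-1},x_j)$ and to $s_0=s_{m+1}:=1$ outside $[x_0,x_m]$. The generating function of the sine point process is
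\begin{equation}\label{F}
F(\vec x,\vec s)=\det\big(1-\mathcal K(1-s)\big)=\mathbb E\Big[\prod_{j=1}^m s_j^{\#\{\text{points in }(x_{j-1},x_j)\}}\Big],
\end{equation}
where $\mathcal K$ is the operator with kernel $\frac{\sin(x-y)}{\pi(x-y)}$. We find the asymptotics of $F(r\vec x,\vec s)$ as $r\to+\infty$ for every $\vec x$ and every $\vec s$. The earlier results are best sorted by the number of intervals on which $s$ vanishes.

\medskip
If $s$ does not vanish, then $F$ is a Wiener--Hopf determinant with jump singularities. Its asymptotics go back to Basor and Widom \cite{BW}; see \cite[Theorem 1.1]{C} for the explicit formula when all $s_j>0$. Complex jumps, with restrictions on their arguments, are treated in \cite{BSW,Koz}.

For a single gap, the formula
\begin{equation}\label{dyson}
\log F((-r,r),0)=-\frac{r^2}2-\frac14\log r+c_0+\cO(r^{-1}),\qquad c_0=\frac1{12}\log2+3\zeta'(-1),
\end{equation}
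was predicted by Dyson \cite{Dyson} and proved in \cite{K,E,DIKZ}. Charlier \cite[Theorem 1.2]{C} allowed one $s_j$ to be zero and all the others to be positive. With the gap scaled to $(-1,1)$, his result reads
\begin{multline}\label{charlier}
\log\frac{F(r\vec x,\vec s)}{F((-r,r),0)}=\sum_j\Big(2ir\beta_j\sqrt{x_j^2-1}-\beta_j^2\log\Big(4rx_j\sqrt{x_j^2-1}\Big)+\log\big(G(1+\beta_j)G(1-\beta_j)\big)\Big)\\
+\sum_{j\ne k}\beta_j\beta_k\log\Big|\frac{w(x_j)-w(x_k)}{w(x_j)w(x_k)-1}\Big|+\cO\Big(\frac{\log r}r\Big).
\end{multline}
Here the sums omit the points $\pm1$, $\beta_j=\frac1{2\pi i}\log\frac{s_j}{s_{j+1}}$, $w(x)=x+\sqrt{x^2-1}$, the root has the sign of $x$, and $G$ is Barnes' function. The numerical evidence in \cite{C} indicates that the error should be $\cO(r^{-1})$.

With $N\ge2$ gaps, the results we know of concern $\vec s\in\{0,1\}^m$. Following Widom \cite{W}, Deift, Its and Zhou \cite{DIZ} showed that
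\begin{equation}\label{diz}
\log F(r\vec x,\vec s)=-\gamma r^2+\log\theta(rV)+\widehat G_1\log r+o(\log r),
\end{equation}
where $\widehat G_1$ is a time average of a combination of $\theta$-functions. Under a Diophantine condition on the vector $V$, the remainder is an undetermined constant plus $\cO(r^{-1})$. For $N=2$, Fahs and Krasovsky \cite{FK} proved that $\widehat G_1=-\frac12$ and computed the constant. In a footnote to the remark after their Theorem 1, they conjectured a formula for all $N$. Analogues of \eqref{diz} for the Bessel and confluent hypergeometric kernels appear in \cite{BCL,XZZ}, again with undetermined constants. For Hankel determinants with a multi-cut regular potential, the corresponding constant was found in \cite{CFWW}.

\medskip
Theorem \ref{thm1} below covers all $\vec s\in[0,+\infty)^m$. It proves the conjecture of \cite{FK} and removes the logarithm from the error in \eqref{charlier}. Theorem \ref{thm2} covers all $\vec s\in\C^m$.

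\subsection{Main results}

After merging intervals, we may assume that no two consecutive $s_j$ vanish. The closed intervals on which $s=0$ are the \emph{gaps} $J_k=[a_k,b_k]$, $k=1,\dots,N$, numbered from left to right. Their union is $J$, and $N=0$ is allowed. The $x_j$ that are not endpoints of gaps are the \emph{jump points} $y_{N+1},\dots,y_d$, where $d=m+1-N$. We put $J_\alpha=\{y_\alpha\}$ for $\alpha>N$, and call $J_1,\dots,J_d$ the \emph{sites}. Away from the sites we write
\begin{equation}\label{beta}
s(x)=\exp\Big(2\pi i\sum_{\alpha:\,J_\alpha\subset(x,\infty)}\beta_\alpha\Big),\qquad \beta\in\cH:=\{\beta\in\C^d:\beta_1+\dots+\beta_d=0\}.
\end{equation}
Thus $e^{2\pi i\beta_\alpha}$ is the ratio of the values of $s$ to the left and to the right of $J_\alpha$. If $\vec s\in[0,+\infty)^m$, there is exactly one purely imaginary choice of $\beta$.

Let $\cR(z)=\prod_{k=1}^N(z-a_k)(z-b_k)$, and let $\sqrt{\cR(z)}\sim z^N$ be analytic in $\C\setminus J$. Define
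\[
\phi'=\frac q{\sqrt\cR},\qquad \ell_\alpha'=\frac{p_\alpha}{\sqrt\cR}\quad(\alpha\le N),\qquad \ell'_\alpha=\frac1{\sqrt\cR}\Big(p_\alpha+\frac{\sqrt{\cR(y_\alpha)}}{z-y_\alpha}\Big)\quad(\alpha>N).
\]
The real polynomials $q$ (monic, of degree $N$) and $p_\alpha$ (of degree less than $N$) are fixed by
\begin{equation}\label{periods}
\oint_k\phi'\,dz=0,\qquad\oint_k\ell_\alpha'\,dz=2\pi i\,\delta_{\alpha k},\qquad k=1,\dots,N,
\end{equation}
where $\oint_k$ is taken over a narrow counterclockwise loop around $J_k$. These linear systems are uniquely solvable, because a solution of the homogeneous system has a zero in every gap. By the residue theorem, there are primitives on $\C\setminus(-\infty,x_m]$ such that
\[
\phi(z)=z-\frac\gamma z+\cO(z^{-2}),\qquad\ell_\alpha(z)=\log z+\cO(z^{-1}),\qquad z\to\infty.
\]
This defines $\gamma$. The functions $\Re\phi$ and $\Re\ell_\alpha$ are constant on each gap. We define $\vec\phi\in\R^d$ and a real $d\times d$ matrix $B$ by
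\[
\phi_\alpha=\Re\phi\big|_{J_\alpha},\qquad B_{\alpha\alpha'}=\Re\ell_\alpha\big|_{J_{\alpha'}},
\]
except that $B_{\alpha\alpha}=\lim_{z\to y_\alpha}(\Re\ell_\alpha(z)-\log|z-y_\alpha|)$ for $\alpha>N$. For $\iota\in\Z$ and $\nu\in\C^N$, set
\begin{equation}\label{theta}
\theta_\iota(\nu)=\sum_{\substack{n\in\Z^N\\ n_1+\dots+n_N=\iota}}\exp\Big(\sum_{k,l=1}^Nn_kB_{kl}n_l+2\pi i\,n\cdot\nu\Big),\qquad\theta=\theta_0.
\end{equation}
The series converge by Lemma \ref{lem:basic}(c). Eliminating $n_1$ identifies $\theta$ with the Riemann $\theta$-function of the surface of $\sqrt\cR$, with $A$-cycles around $J_2,\dots,J_N$, evaluated at $(\nu_k-\nu_1)_{k\ge2}$. By Poisson summation, $\theta>0$ on $\R^N$. For $N\le1$ we have $\theta\equiv1$. The leading term of our asymptotics is
\begin{multline}\label{main}
\cF(r,\beta)=e^{-\gamma r^2+2ir\beta\cdot\vec\phi+\beta^TB\beta}\;\frac{\theta(\nu)}{\theta(0)}\;\prod_{\alpha>N}\frac{G(1+\beta_\alpha)G(1-\beta_\alpha)}{(2r\phi'(y_\alpha))^{\beta_\alpha^2}}\\
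\times\frac{e^{Nc_0}}{r^{N/4}}\;\frac{\prod_{k<l}\big((a_l-a_k)(b_l-b_k)\big)^{1/4}}{\prod_k|q(a_k)q(b_k)|^{1/8}},
\end{multline}
where
\begin{equation}\label{nu}
\nu_k=\frac{r\phi_k}\pi+\frac{(B\beta)_k}{\pi i},\qquad k=1,\dots,N.
\end{equation}

\begin{theorem}\label{thm1}
Let $\vec s\in[0,+\infty)^m$, and let $\beta$ be the purely imaginary vector satisfying \eqref{beta}. As $r\to+\infty$,
\begin{equation}\label{eq:thm1}
F(r\vec x,\vec s)=\cF(r,\beta)\big(1+\cO(r^{-1})\big).
\end{equation}
More precisely, for every $K\ge1$,
\begin{equation}\label{expansion}
\log F(r\vec x,\vec s)=\log\cF(r,\beta)+\sum_{k=1}^{K-1}\frac{c_k(r)}{r^k}+\cO(r^{-K}).
\end{equation}
Each $c_k(r)$ is bounded: it is a polynomial in the numbers $r^{\pm2\beta_\alpha}$, $\alpha>N$, whose coefficients are continuous functions of $r\vec\phi\in(\R/2\pi\Z)^d$. The estimates are uniform for $\vec x$ in compact subsets of $\{x_0<\dots<x_m\}$ and for the nonzero $s_j$ in compact subsets of $(0,+\infty)$.
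\end{theorem}

The case $\beta=0$ is the formula conjectured in \cite{FK}. In particular, $\widehat G_1=-N/4$ in \eqref{diz}.

\begin{corollary}\label{cor}
For all $a_1<b_1<\dots<a_N<b_N$, as $r\to+\infty$,
\begin{multline*}
\log\det(1-\mathcal K|_{rJ})=-\gamma r^2-\frac N4\log r+\log\frac{\theta(r\phi_1/\pi,\dots,r\phi_N/\pi)}{\theta(0)}\\
+\frac14\sum_{k<l}\log\big((a_l-a_k)(b_l-b_k)\big)-\frac18\sum_k\log|q(a_k)q(b_k)|+Nc_0+\cO(r^{-1}).
\end{multline*}
\end{corollary}

For complex $\vec s$, several choices of $\beta$ in \eqref{beta} contribute, as in the Basor--Tracy formula for Toeplitz determinants \cite{BT,DIK}. For $\beta\in\cH$ write $\beta'=(\beta_\alpha)_{\alpha>N}$, and let $|\cdot|$ be the Euclidean norm. Put
\[
\Lambda=\{n\in\cH\cap\Z^d:\ n_k=0\text{ for }2\le k\le N\},\qquad\mu(\beta)=\min_{n\in\Lambda}|\Re\beta'+n'|^2.
\]
The map $n\mapsto n'$ is injective on $\Lambda$.

\begin{theorem}\label{thm2}
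Fix $\vec x$ and the gaps, let $\vec s$ be given by \eqref{beta}, and let $\vec s_{\rm abs}=(|s_1|,\dots,|s_m|)$. As $r\to+\infty$, uniformly for $\beta$ in compact subsets of $\cH$,
\begin{equation}\label{eq:thm2}
F(r\vec x,\vec s)=\sum_{\substack{n\in\Lambda\\|\Re\beta'+n'|^2<\mu(\beta)+1}}\cF(r,\beta+n)+\cO\Big(F(r\vec x,\vec s_{\rm abs})\,r^{-\mu(\beta)-1}\Big).
\end{equation}
\end{theorem}

The term with index $n$ has size $F(r\vec x,\vec s_{\rm abs})\,r^{-|\Re\beta'+n'|^2}$ away from the zeros of its $\theta$- and $G$-factors. So the error in \eqref{eq:thm2} again lies one power of $r$ below the leading order. We do not treat the transitional regimes in which some $s_j\to0$, or two points merge, as $r\to+\infty$; see \cite{BDIK,FK} for examples of these.

\begin{remark}\label{rem:one}
For $N=1$ and $J=[-1,1]$, with $w_\alpha=w(y_\alpha)$, we have $\phi=\sqrt{z^2-1}$, $e^{\ell_1}=\frac w2$ and $e^{\ell_\alpha}=\frac w2\,\frac{w-w_\alpha}{w-1/w_\alpha}$. Eliminating $\beta_1$ gives
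\[
\beta^TB\beta=\sum_{\substack{\alpha,\alpha'>1\\ \alpha\ne\alpha'}}\beta_\alpha\beta_{\alpha'}\log\Big|\frac{w_\alpha-w_{\alpha'}}{w_\alpha w_{\alpha'}-1}\Big|-\sum_{\alpha>1}\beta_\alpha^2\log\big(2(y_\alpha^2-1)\big).
\]
Hence \eqref{dyson} and \eqref{charlier} imply that $F/\cF\to1$ when $N=1$. The proof of Theorem \ref{thm1} uses this fact for $m\le2$.
\end{remark}

\begin{remark}\label{rem:sharp}
For $N=0$ we have $\phi=z$, $\ell_\alpha=\log(z-y_\alpha)$, and \eqref{c1} below gives
$c_1=i\sum_{\alpha\ne\alpha'}\beta_\alpha^2\beta_{\alpha'}/(y_\alpha-y_{\alpha'})$. For $m=1$ this equals $(\log s_1)^3/(4\pi^3(x_1-x_0))$. So the error in \eqref{eq:thm1} cannot be improved in general.
\end{remark}

\subsection{Applications of Theorems \ref{thm1} and \ref{thm2}}

\paragraph{Thinning.} For $\vec s\in[0,1]^m$, delete each point in $(rx_{j-1},rx_j)$ independently with probability $s_j$. Then $F(r\vec x,\vec s)$ is the probability that no point survives in $(rx_0,rx_m)$, see \cite[Section 1.2]{C}. Theorem \ref{thm1} gives its asymptotics for every piecewise constant thinning.

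\paragraph{Conditioning.} Let $N\ge2$ and condition the process to have no point in $rJ$. Let $X\in\Z^{N-1}$ count the points in the intervals $(rb_k,ra_{k+1})$. With $\mathbf e_k$ the standard basis vectors, put
\[
v_k=\frac{\phi_{k+1}-\phi_k}\pi,\qquad\Sigma_{kl}=-\frac1{2\pi^2}(\mathbf e_{k+1}-\mathbf e_k)^TB(\mathbf e_{l+1}-\mathbf e_l).
\]
Apply Theorem \ref{thm2} with no jump points and $\beta=\sum t_k(\mathbf e_{k+1}-\mathbf e_k)$, $t\in[0,1]^{N-1}$. It shows that $\mathbb E[e^{2\pi it\cdot X}]$ is, up to $\cO(r^{-1})$, the normalized periodization of $e^{2\pi irt\cdot v-2\pi^2t^T\Sigma t}$. Taking Fourier coefficients, we get, uniformly in $n$,
\[
\mathbb P(X=n)=\frac{e^{-\frac12(n-rv)^T\Sigma^{-1}(n-rv)}}{\sum_{l\in\Z^{N-1}}e^{-\frac12(l-rv)^T\Sigma^{-1}(l-rv)}}+\cO(r^{-1}).
\]
This is the counterpart of the discrete Gaussian law of filling fractions in multi-cut ensembles \cite{BG}.

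\paragraph{Outline.} Sections \ref{sec:model} and \ref{sec:diff} express the derivatives of $\log F$ through a Riemann--Hilbert (RH) problem, which is analyzed in Section \ref{sec:RH}. In \cite{DIZ,FK}, the oscillatory corrections to these derivatives are handled by averaging. We show instead that they form an exact differential in $\vec x$ to all orders, with an explicit primitive of size $\cO(r^{-1})$. The primitive is an integral of a one-form of Malgrange--Bertola type \cite{B}. In Section \ref{sec:proof1} this gives Theorem \ref{thm1} up to a constant independent of $\vec x$. We find the constant by moving the gaps far apart, an idea of Fahs and Krasovsky \cite{FK}. Section \ref{sec:proof2} deduces Theorem \ref{thm2} from Theorem \ref{thm1} by the maximum principle.

\section{Model RH problem}\label{sec:model}

In Sections \ref{sec:model}--\ref{sec:proof1}, we take $\vec s\in[0,+\infty)^m$ and $\beta$ imaginary unless stated otherwise. We use the matrices
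\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\sigma_+=\sigma_-^T=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad\Omega=\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix},
\]
which satisfy $\Omega\sigma=i\sigma_3\Omega$. Subscripts $\pm$ on functions denote boundary values from $\pm\Im z>0$.

We have $F(r\vec x,\vec s)=\det(1-\mathcal K_r(1-s))$, where $\mathcal K_r$ has kernel
\[
\frac{\sin r(x-y)}{\pi(x-y)}=\frac{\mathbf f(x)^T\mathbf g(y)}{x-y},\qquad\mathbf f(x)=\binom{e^{irx}}{-e^{-irx}},\quad\mathbf g(x)=\frac1{2\pi i}\binom{e^{-irx}}{e^{irx}}.
\]
By \eqref{F}, this determinant is positive. The theory of integrable operators (\cite{IIKS}, \cite[Lemma 2.12]{DIZ}, \cite[Section 2]{C}) therefore provides a matrix $Y$ with the following properties. It is analytic off $[x_0,x_m]$, has determinant $1$, has at most logarithmic singularities at the $x_j$, and satisfies $Y(\infty)=I$ and $Y_+=Y_-(I-2\pi i(1-s)\mathbf f\mathbf g^T)$. Moreover, the kernel of $(1-\mathcal K_r(1-s))^{-1}\mathcal K_r$ equals $\varrho=\mathbf g^TY_+^{-1}(Y_+\mathbf f)'$ on the diagonal. Define
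\[
\Phi(z)=Y(z)e^{irz\sigma_3}(I-\sigma_\pm),\qquad\pm\Im z>0.
\]

\subsubsection*{RH problem for $\Phi$}
\begin{itemize}
\item[(a)] $\Phi$ is analytic in $\C\setminus\R$.
\item[(b)] $\Phi_+=\Phi_-\begin{pmatrix}s(x)&-1\\1&0\end{pmatrix}$ on $\R\setminus\{x_0,\dots,x_m\}$.
\item[(c)] $\Phi(z)=(I+\cO(z^{-1}))e^{irz\sigma_3}(I-\sigma_\pm)$ as $z\to\infty$, $\pm\Im z>0$.
\item[(d)] For $z$ near $x_j$ with $\Im z>0$, $\Phi(z)=G_j(z)\big(I+\frac{s_{j+1}-s_j}{2\pi i}\log(z-x_j)\,\sigma_-\big)$, where $G_j$ is analytic at $x_j$.
\end{itemize}
Property (d) holds because continuation once around $x_j$ multiplies $\Phi$ on the right by $I+(s_{j+1}-s_j)\sigma_-$. In terms of $\Phi$, the continuous function $\varrho$ is
\begin{equation}\label{rho}
\varrho=-\frac1{2\pi i}[\Phi_+^{-1}\Phi_+']_{12}.
\end{equation}

\section{Differential identities}\label{sec:diff}

Let $A=\Phi'\Phi^{-1}$, which is a rational function, and let $\st=\tr(\Phi^{-1}\Phi'\sigma_3)$. The first identity below goes back to \cite{JMMS}.

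\begin{proposition}
The function $\tr A^2$ has at most a simple pole at each $x_j$, and
\begin{align}
\partial_{x_j}\log F(r\vec x,\vec s)&=\tfrac12\Res_{x_j}\tr A^2,\label{dx}\\
s_k\partial_{s_k}\log F(r\vec x,\vec s)&=\frac1{4\pi i}\int_{x_{k-1}}^{x_k}(\st_++\st_-)\,dx.\label{ds}
\end{align}
\end{proposition}

\begin{proof}
Jacobi's formula gives $\partial_{x_j}\log F=(s_j-s_{j+1})\varrho(x_j)$ and $\partial_{s_k}\log F=\int_{x_{k-1}}^{x_k}\varrho\,dx$. By (d),
\[
\tfrac12\tr A^2=\frac{s_{j+1}-s_j}{2\pi i}\,\frac{[G_j^{-1}G_j']_{12}}{z-x_j}+\text{analytic},\qquad[G_j^{-1}G_j']_{12}=[\Phi^{-1}\Phi']_{12}\quad(\Im z>0).
\]
With \eqref{rho}, this proves \eqref{dx}. By (b), $\st_++\st_-=-2s[\Phi_+^{-1}\Phi_+']_{12}=4\pi i\,s\varrho$, which proves \eqref{ds}.
\end{proof}

\section{Riemann--Hilbert analysis for $s_1,\dots,s_m\in[0,+\infty)$}\label{sec:RH}

From now on, $t$ stands for any one of $x_0,\dots,x_m$, and a dot denotes $\partial_t$ at fixed $z$, $r$ and $\beta$. The letter $e$, when used as a point, runs over the endpoints of the gaps. We put $\varepsilon_{a_k}=-1$ and $\varepsilon_{b_k}=1$.

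\subsection{The $g$-function}

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] $\phi$ is analytic in $\C\setminus J$, $\phi_++\phi_-=2\phi_k$ on $J_k$, and $\phi'>0$ on $\R\setminus J$. Also $\Im\phi(z)/\Im z\ge1$ off $\R$, and $\gamma=\frac1\pi\int_J\Im\phi_+\,dx$.
\item[(b)] $\ell_{\alpha,+}+\ell_{\alpha,-}=2B_{\alpha k}$ on $J_k$. On $\R\setminus J$, $\Im\ell_{\alpha,\pm}$ equals $\pm\pi$ to the left of $J_\alpha$ and $0$ to its right. In particular, $e^{\ell_\alpha}$ is analytic in $\C\setminus J$.
\item[(c)] $B$ is symmetric. If $n\in\R^N$ has sum zero, then
$\sum n_kB_{kl}n_l=-\frac1{2\pi}\iint_\C|\nabla\sum n_k\Re\ell_k|^2$, which is negative for $n\neq0$.
\item[(d)] $\ell_\alpha(z)=\log z-\phi_\alpha/z+\cO(z^{-2})$ as $z\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $\phi'$ and $\ell_\alpha'$ are real on $\R\setminus J$ and have opposite, purely imaginary boundary values on $J$. With \eqref{periods}, this gives (b) and the analyticity and jump of $\phi$. By \eqref{periods}, $q$ has exactly one zero inside each gap. Hence $\phi'>0$ off $J$, and on each gap $\Im\phi_+$ increases from $0$ and then decreases to $0$. The rest of (a) follows from $\phi(z)=z+\frac1\pi\int_J\frac{\Im\phi_+(x)}{x-z}dx$.

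For (c), write $\Re\ell_\alpha(z)=\int\log|z-x|\,d\mu_\alpha(x)$, where $\mu_\alpha=\frac1{2\pi}\Delta\Re\ell_\alpha$ is a signed measure on the sites with $\mu_\alpha(J_{\alpha'})=\delta_{\alpha\alpha'}$. Then $B_{\alpha\alpha'}=\iint\log|x-y|\,d\mu_\alpha d\mu_{\alpha'}$ unless $\alpha=\alpha'>N$. This gives the symmetry, and Green's formula gives the quadratic form.

For (d), integrate $\frac1{2\pi i}\phi\,\ell_\alpha'$ over a large circle and contract the contour. Since $(\phi-\phi_k)\ell_\alpha'$ is analytic near $J_k$, the result is $\phi_\alpha$.
\end{proof}

We combine the $g$-function $\phi$ and the Szeg\H o function of $s$ into
\[
h=ir\phi+\sum_{\alpha=1}^d\beta_\alpha\ell_\alpha.
\]
With $\nu$ as in \eqref{nu} and $h_1=-ir\gamma-\beta\cdot\vec\phi$, Lemma \ref{lem:basic} gives
\begin{equation}\label{hjumps}
e^{h_+-h_-}=s\ \text{ on }\R\setminus J,\qquad h_++h_-=2\pi i\nu_k\ \text{ on }J_k,\qquad h=irz+\frac{h_1}z+\cO(z^{-2}).
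\end{equation}

\begin{lemma}\label{lem:var}
For every $\beta\in\cH$, the rational function $(h')^2$ satisfies
\[
\sum_j\dot x_j\Res_{x_j}(h')^2=\partial_t\big(-\gamma r^2+2ir\beta\cdot\vec\phi+\beta^TB\beta\big).
\]
\end{lemma}

\begin{proof}
The function $\dot hh'$ is analytic off the sites, and its integral over a large circle is $2\pi i\cdot ir\dot h_1$. Put $u_\alpha=ir\phi_\alpha+(B\beta)_\alpha$. If $x_j\in J_\alpha$, then
\[
\dot h-\dot u_\alpha=-\dot x_jh'+\cO(|z-x_j|^{1/2}),\qquad z\to x_j.
\]
Also, $(\dot h-\dot u_\alpha)h'$ has no jump on $J_\alpha$, by \eqref{hjumps}. So the integral of $\frac1{2\pi i}\dot hh'$ around $J_\alpha$ equals $\beta_\alpha\dot u_\alpha-\sum_{x_j\in J_\alpha}\dot x_j\Res_{x_j}(h')^2$. Summing over $\alpha$, the left side of the claim equals $\sum\beta_\alpha\dot u_\alpha-ir\dot h_1$, which is the right side.
\end{proof}

\subsection{Opening of the lenses}

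We open a lens around each component of $\R\setminus\{x_0,\dots,x_m\}$ on which $s>0$. The two unbounded lenses are sectors near infinity. Put $S=\Phi(I+s^{-1}\sigma_\pm)$ in the part of each lens where $\pm\Im z>0$, and $S=\Phi$ elsewhere. Then $S=(I+\cO(z^{-1}))e^{irz\sigma_3}$ at infinity. With all contours oriented from left to right, the jump matrix of $S$ is
\begin{equation}\label{Sjumps}
\sigma\ \text{ on }J,\qquad s^{\sigma_3}\ \text{ on }\R\setminus J,\qquad I\mp s^{-1}\sigma_\pm\ \text{ on the lens boundaries in }\pm\Im z>0.
\end{equation}

\subsection{Global parametrix}

For now, $\nu\in\C^N$ is a free parameter.

\subsubsection*{RH problem for $P=P(z;\nu)$}
\begin{itemize}
\item[(a)] $P$ is analytic in $(\C\cup\{\infty\})\setminus J$, and $P(\infty)=I$.
\item[(b)] $P_+=P_-e^{\pi i\nu_k\sigma_3}\sigma e^{-\pi i\nu_k\sigma_3}$ on $(a_k,b_k)$.
\item[(c)] $P(z)=\cO(|z-e|^{-1/4})$ at each endpoint $e$.
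\end{itemize}
By Liouville's theorem, a solution is unique and has determinant $1$. In particular,
\begin{equation}\label{P0}
P(z;0)=\Omega^{-1}\Big(\prod_k\frac{z-b_k}{z-a_k}\Big)^{\sigma_3/4}\Omega.
\end{equation}
This problem was solved by $\theta$-functions in \cite{DIZ}. We use the following form of the solution. Let $\mathbf u=\frac1{2\pi i}(\ell_1,\dots,\ell_N)$, let $\varphi_k=\Im\ell_{k,+}$ on $J_k$, and let
\[
\kappa(z)=\exp\Big(\frac1{2\pi}\sum_k\int_{J_k}\frac{\varphi_k(x)-\pi/2}{x-z}\,dx\Big).
\]

\begin{lemma}\label{lem:P}
If $\theta(\nu)\ne0$, then
\begin{equation}\label{P}
P=\frac\kappa{\theta(\nu)}\begin{pmatrix}\theta(\nu+\mathbf u)&-i\theta_1(\nu-\mathbf u)\\ i\theta_{-1}(\nu+\mathbf u)&\theta(\nu-\mathbf u)\end{pmatrix}.
\end{equation}
The matrix $\theta(\nu)P$ satisfies (b) and (c) for every $\nu\in\C^N$.
\end{lemma}

\begin{proof}
The entries are analytic off $J$ because each $e^{\ell_k}$ is analytic and nonzero there. At infinity, $\theta(\nu\pm\mathbf u)\to\theta(\nu)$ and the off-diagonal entries are $\cO(z^{-1})$. The function $\varphi_k$ is H\"older continuous, with $\varphi_k(a_k)=\pi$ and $\varphi_k(b_k)=0$. Hence $\kappa=\cO(|z-e|^{-1/4})$, which gives (c). On $J_k$ we have $\kappa_+=-ie^{i\varphi_k}\kappa_-$. Lemma \ref{lem:basic}(b) and the shift $n\mapsto n+\mathbf e_k$ in \eqref{theta} give
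\[
\theta_\iota(\nu+\mathbf u_\pm)=e^{\mp i\varphi_k-2\pi i\nu_k}\,\theta_{\iota+1}(\nu-\mathbf u_\mp).
\]
These two relations imply (b).
\end{proof}

Write $\Theta_k=\partial_{\nu_k}\log\theta(\nu)$, and note that $\sum_k\Theta_k=0$. Formula \eqref{tauP} below is a known expression for an algebro-geometric tau function \cite{KK,DIKapZ}. We include a proof in our notation.

\begin{lemma}\label{lem:ids}
The matrix $\theta(\nu)P^{-1}P'$ is entire in $\nu$, and
\begin{equation}\label{T}
T:=\tr(P^{-1}P'\sigma_3)=\frac1{\pi i}\sum_k\Theta_k\,\ell_k'.
\end{equation}
For real $\nu$, the function $\frac12\tr(P'P^{-1})^2$ equals $\frac1{16(z-e)^2}+\frac{H_e}{z-e}+\cO(1)$ near $e$, where
\begin{equation}\label{tauP}
H_e=\partial_e\log\frac{\theta(\nu)}{\theta(0)}+\frac18\sum_{e'\ne e}\frac{\varepsilon_e\varepsilon_{e'}}{e-e'}
\end{equation}
and the derivative is taken at fixed $\nu$.
\end{lemma}

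\begin{proof}
Fix $y>x_m$, and define $\ell_y$ as if $y$ were a jump point. The functions $\rho=\exp\frac12(\log(z-y)-\ell_y)$ and $\tilde\rho=-\rho e^{\ell_y}$ are analytic off $J$, with $\rho(y)\ne0$ and $\tilde\rho(y)=0$. By the symmetry in Lemma \ref{lem:basic}(c), $\tilde\rho_\mp=e^{\ell_k(y)}\rho_\pm$ on $J_k$. So, by Lemma \ref{lem:P} with $\nu-\mathbf u(y)$ in place of $\nu$, the row vector
\[
\psi=\kappa\Big(\rho\,\theta\big(\nu-\mathbf u(y)+\mathbf u\big),\ -i\tilde\rho\,\theta_1\big(\nu-\mathbf u(y)-\mathbf u\big)\Big)
\]
has the same jumps as $P(\cdot\,;\nu)$. It is bounded at infinity, so $\psi P^{-1}$ is constant. Evaluating this constant at $y$ gives
\[
(1,0)\,P(y)^{-1}P(z)=\frac{\psi(z)}{\kappa(y)\rho(y)\theta(\nu)}.
\]
Now differentiate at $z=y$. The two sides of \eqref{T} are seen to differ by $2(\log\kappa\rho)'(y)$, which does not depend on $\nu$. Both sides vanish at $\nu=0$, by \eqref{P0} and because $\theta$ is even. This proves \eqref{T} for $z>x_m$, and hence everywhere.

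The same formula shows that the first row of $\theta P^{-1}P'$ is entire in $\nu$ for $z>x_m$. So is the second row, since $P(z;-\nu)=\sigma P(z;\nu)\sigma^{-1}$. The function $\theta^2P^{-1}P'$ is jointly analytic in $(z,\nu)$. Its remainder under local Weierstrass division by $\theta$ is analytic in $z$ and vanishes for $z>x_m$. So $\theta P^{-1}P'$ is entire in $\nu$ for all $z\notin J$.

We turn to \eqref{tauP}. Near $J_k$, the matrix $Pe^{\pi i\nu_k\sigma_3}P(\cdot\,;0)^{-1}$ is analytic. Hence $P'P^{-1}=\sum_eA_e/(z-e)$, where $A_e$ has eigenvalues $\pm\frac14$, and $\partial_eP\,P^{-1}=-A_e/(z-e)$. Let $W$ equal $\partial_{\nu_k}P\,P^{-1}$ outside the loop around $J_k$, and $\partial_{\nu_k}P\,P^{-1}+\pi iP\sigma_3P^{-1}$ inside it. Then $W$ is analytic off the loop and vanishes at infinity, so
\[
W(z)=\frac12\oint_k\frac{(P\sigma_3P^{-1})(y)}{y-z}\,dy.
\]
Since $\partial_{\nu_k}(P'P^{-1})=W'+[W,P'P^{-1}]$, we find
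\[
\partial_{\nu_k}H_e=\tr\big(A_eW'(e)\big)=\frac12\oint_k\frac{\tr(A_eP\sigma_3P^{-1})}{(y-e)^2}\,dy=\frac12\,\partial_e\oint_kT\,dy=\partial_e\Theta_k.
\]
Finally, \eqref{tauP} holds at $\nu=0$ by \eqref{P0}.
\end{proof}

From now on $\nu$ is given by \eqref{nu}. It is real for imaginary $\beta$, so $\theta(\nu)$ is bounded away from zero. The global parametrix is
\[
\Phi^{(\infty)}=P(z;\nu)\,e^{h(z)\sigma_3}.
\]
By \eqref{hjumps}, it has the same jumps on $\R$ and the same behavior at infinity as $S$.

\subsection{Local parametrices}\label{sec:local}

Let $\cD_j$ be small disjoint disks centered at the $x_j$, with radii independent of $r$. We define a conformal map $f_j$ near $\overline{\cD_j}$ and a matrix $\Psi_j^0(\zeta)$, $\pm\Im\zeta>0$, according to the type of $x_j$. All branches are principal.
\[
\begin{array}{lll}
x_j=y_\alpha:&f_j=r(\phi-\phi_\alpha),&\Psi_j^0=\zeta^{\beta_\alpha\sigma_3}e^{i\zeta\sigma_3}s_{j+1}^{\pm\sigma_3/2},\\[3pt]
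x_j=b_k:&f_j=r^2(\phi-\phi_k)^2,&\Psi_j^0=\zeta^{\sigma_3/4}\,\Omega\,e^{i\sqrt\zeta\sigma_3}s_{j+1}^{\pm\sigma_3/2},\\[3pt]
x_j=a_k:&f_j=-r^2(\phi-\phi_k)^2,&\Psi_j^0=(-\zeta)^{-\sigma_3/4}\,\Omega\,e^{-i\sqrt{-\zeta}\sigma_3}s_j^{\pm\sigma_3/2}.
\end{array}
\]
Each $f_j$ is real and increasing on the real line, with $f_j(x_j)=0$ and
\begin{equation}\label{fprime}
f_j'(y_\alpha)=r\phi'(y_\alpha),\qquad f_j'(e)=\frac{4r^2q(e)^2}{|\cR'(e)|}.
\end{equation}
The confluent hypergeometric and Bessel model problems give matrices $\Psi_j(\zeta)$, independent of $r$ and $\vec x$, with the following properties (see Appendix \ref{app}).
\begin{itemize}
\item[(M1)] $\Psi_j$ has the jumps \eqref{Sjumps} that $S$ has near $x_j$, with rays as lens boundaries. The imaginary axis lies outside the lenses. Also $\det\Psi_j=1$, and $\Psi_j=\cO(\log\zeta)$ at $0$.
\item[(M2)] $Q_j:=\Psi_j(\Psi_j^0)^{-1}\sim I+\sum_{k\ge1}Q_{j,k}\zeta^{-k}$ as $\zeta\to\infty$. The expansion is uniform in all directions and may be differentiated.
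\item[(M3)] Up to a constant diagonal right factor in each half-plane, $\Psi_j$ depends only on the type of $x_j$ and, at a jump point, on $\beta_\alpha$. At a jump point, $\frac{\sin\pi\beta_\alpha}{\pi\beta_\alpha}Q_{j,k}$ is entire in $\beta_\alpha$, and the diagonal part of $Q_{j,1}$ is $\frac{\beta_\alpha^2}{2i}\sigma_3$.
\end{itemize}
We choose the lenses so that $f_j$ maps their boundaries into these rays. The matrix
\[
E_j=\Phi^{(\infty)}\,\Psi_j^0(f_j)^{-1}
\]
has no jumps and is $\cO(|z-x_j|^{-1/2})$, so it is analytic near $\overline{\cD_j}$. The local parametrix is $E_j\Psi_j(f_j)$. The $z$-dependent exponentials in $E_j$ cancel, and we get
\begin{equation}\label{Ehat}
E_j=\widehat E_j\,r^{-\eta_j\sigma_3},\qquad\eta_j=\beta_\alpha,\ \tfrac12,\ -\tfrac12\quad\text{for}\quad x_j=y_\alpha,\ b_k,\ a_k.
\end{equation}
Here $\widehat E_j$, like $e^{2\pi i\nu_k}$, depends on $r$ only through
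\[
\vartheta=r\vec\phi\in\mathbb T:=(\R/2\pi\Z)^d.
\]
In particular, $\widehat E_j^{\pm1}$ and $\widehat E_j'$ are bounded. By \eqref{P} on $\partial\cD_j$ and Cauchy's formula, $\theta(\nu)\widehat E_j^{\pm1}$ extends to an entire function of $\beta\in\cH$, continuous in $\vartheta$.

\subsection{Small norm problems}

Let $R=S(\Phi^{(\infty)})^{-1}$ outside the disks, and $R=S\,\Psi_j(f_j)^{-1}E_j^{-1}$ in $\cD_j$. Then $R$ is analytic in the disks and $R(\infty)=I$. Its jump on the clockwise circle $\partial\cD_j$ is $E_jQ_j(f_j)E_j^{-1}$, which is $I+\cO(r^{-1})$ by \eqref{Ehat}. On the remaining parts of the lens boundaries, the jump is $I+\cO(e^{-2r|\Im z|})$ by Lemma \ref{lem:basic}(a). Small norm theory \cite{DKMVZ} gives
\begin{equation}\label{R}
R=I+\cO(r^{-1}),\qquad R'=\cO(r^{-1}).
\end{equation}
Since the radii can be varied, the second bound holds throughout the disks, and outside them at any fixed distance from the lens boundaries.

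We now interpolate between $\Phi^{(\infty)}$ and $S$. Fix $K\ge1$. By (M2), there is a traceless polynomial $M_j(\zeta)$ in $\zeta^{-1}$, of degree at most $K+3$ and without constant term, such that
\begin{equation}\label{M}
Q_j(\zeta)=e^{M_j(\zeta)}+\cO(\zeta^{-K-4}).
\end{equation}
For $\lambda\in[0,1]$ and large $r$, let $R_\lambda$ solve the small norm problem with $R_\lambda(\infty)=I$ whose only jumps are $E_je^{\lambda M_j(f_j)}E_j^{-1}$ on the circles $\partial\cD_j$. It is given by a Neumann series and is smooth in $\lambda$ and $\vec x$. Define
\begin{equation}\label{Philambda}
\Phi_\lambda=\begin{cases}R_\lambda\Phi^{(\infty)}&\text{outside the disks},\\ \cE_j\,e^{\lambda M_j(f_j)}\Psi_j^0(f_j)&\text{in }\cD_j,\end{cases}\qquad\text{where }\cE_j=R_\lambda E_j.
\end{equation}
Then $\Phi_\lambda$ has no jump on the circles. It is analytic in $\C\setminus\R$ with the jumps of $\Phi^{(\infty)}$, it has essential singularities at the $x_j$ in general, and $\Phi_0=\Phi^{(\infty)}$. By Liouville's theorem, it does not depend on the choice of disks. Set
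\begin{equation}\label{W}
\cW=-\int_0^1\sum_j\Res_{x_j}\tr\big(\cE_j^{-1}\cE_j'\,M_j(f_j)\big)\,d\lambda.
\end{equation}

To describe $\cW$, let
\[
Z(\beta,\vartheta)=\theta(\nu)\prod_{\alpha>N}\frac{\sin\pi\beta_\alpha}{\pi\beta_\alpha}.
\]
We call \emph{admissible} a finite sum $g=\sum_{n\in\Lambda}r^{-2n'\cdot\beta'}g_n(\beta,r\vec\phi)$ in which, for some $p$, every $Z^pg_n$ is continuous on $\cH\times\mathbb T$ and entire in $\beta$. The $g_n$ are the \emph{modes} of $g$. Admissible sums form a ring. They are bounded in $r$ for imaginary $\beta$, since $Z>0$ there.

\begin{lemma}\label{lem:W}
There are admissible sums $c_k$, independent of $K$, such that $\cW=\sum_{k=1}^{K-1}r^{-k}c_k+\cO(r^{-K})$. The zero mode $c_{1,0}$ of $c_1$ is such that $\theta(\nu)c_{1,0}$ is continuous on $\cH\times\mathbb T$ and entire in $\beta$.
\end{lemma}

\begin{proof}
We can write $r^{-\eta_j\sigma_3}M_j(f_j)r^{\eta_j\sigma_3}$ as a finite sum $\sum_{k\ge1}r^{-k}\widehat M_{j,k}$. The coefficients are independent of $r$, except that at a jump point the $(1,2)$ entry carries a factor $r^{-2\beta_\alpha}$ and the $(2,1)$ entry a factor $r^{2\beta_\alpha}$. The trace in \eqref{W} equals
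\[
\sum_{k\ge1}r^{-k}\tr\Big(\big(\widehat E_j^{-1}\widehat E_j'+\widehat E_j^{-1}R_\lambda^{-1}R_\lambda'\widehat E_j\big)\widehat M_{j,k}\Big).
\]
Insert the Neumann series of $R_\lambda$. The coefficient of each $r^{-k}$ is a finite sum of iterated Cauchy integrals of products of the matrices $\widehat E_j^{\pm1}$, $\widehat E_j'$ and $\widehat M_{j,l}$, $l\le k$. The required analyticity in $\beta$ follows from (M3) and the last statement of Subsection \ref{sec:local}.

If $N\ge1$, every integer vector has the form $n'$ with $n\in\Lambda$. If $N=0$, the $\widehat E_j$ are diagonal, so each term of a trace contains as many $(1,2)$ entries as $(2,1)$ entries. Again only $n\in\Lambda$ occur. Finally,
\begin{equation}\label{c1}
c_1=-\sum_j\Res_{x_j}\tr\big(\widehat E_j^{-1}\widehat E_j'\,\widehat M_{j,1}\big).
\end{equation}
By Lemma \ref{lem:ids}, $\theta(\nu)\widehat E_j^{-1}\widehat E_j'$ is entire in $\beta$. At a jump point, only the diagonal part of $Q_{j,1}$ contributes to the zero mode, and it is a polynomial in $\beta_\alpha$.
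\end{proof}

All estimates in this section are uniform in the sense of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm1}}\label{sec:proof1}

Put $\Delta=\log F(r\vec x,\vec s)-\log\cF(r,\beta)-\cW$. By Lemma \ref{lem:W}, it suffices to prove that $\Delta=\cO(r^{-K})$.

\subsection{Large $r$ asymptotics for $\partial_{x_j}\log F(r\vec x,\vec s)$}

\begin{proposition}\label{prop:main}
For each $t\in\{x_0,\dots,x_m\}$, we have $\partial_t\Delta=\cO(r^{-K})$, uniformly in the sense of Theorem \ref{thm1}.
\end{proposition}

\begin{proof}
The function $v_j=\dot f_j/f_j'$ is analytic in $\cD_j$ and independent of $r$. It satisfies
\begin{equation}\label{v}
v_j(x_j)=-\dot x_j,\qquad v_j'(x_j)=\partial_t\big[\log f_j'(x_j)\big].
\end{equation}
The matrix $A_\lambda=\Phi_\lambda'\Phi_\lambda^{-1}$ is analytic in $\C\setminus\{x_0,\dots,x_m\}$. Define
\[
\omega(\lambda)=-\frac12\sum_j\Res_{x_j}v_j\tr A_\lambda^2.
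\]
The proposition follows from the next three steps.

\medskip\noindent\emph{Step 1: $\omega(0)=\partial_t\log\cF$.} We have
\[
\tfrac12\tr A_0^2=(h')^2+h'T+\tfrac12\tr(P'P^{-1})^2.
\]
This has at most double poles. The coefficient of $(z-x_j)^{-2}$ is $\beta_\alpha^2$ at $y_\alpha$ and $\frac1{16}$ at an endpoint. By \eqref{v} and \eqref{fprime},
\begin{equation}\label{omega0}
\omega(0)=\frac12\sum_j\dot x_j\Res_{x_j}\tr A_0^2-\partial_t\Big[\sum_{\alpha>N}\beta_\alpha^2\log\phi'(y_\alpha)+\frac1{16}\sum_e\log\frac{q(e)^2}{|\cR'(e)|}\Big].
\end{equation}
Lemma \ref{lem:var} evaluates the contribution of $(h')^2$. Differentiate the identity of that lemma with respect to $\beta$ in a constant direction, and then take the direction to be $(\Theta_1,\dots,\Theta_N,0,\dots,0)\in\cH$. By \eqref{T} and \eqref{nu}, the result is
\[
\sum_j\dot x_j\Res_{x_j}h'T=\sum_k\Theta_k\dot\nu_k.
\]
Together with \eqref{tauP}, this shows that the first term of \eqref{omega0} is the total derivative
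\[
\partial_t\Big[-\gamma r^2+2ir\beta\cdot\vec\phi+\beta^TB\beta+\log\frac{\theta(\nu)}{\theta(0)}+\frac18\sum_{e<e'}\varepsilon_e\varepsilon_{e'}\log(e'-e)\Big].
\]
Since $\frac1{16}\sum_e\log|\cR'(e)|=\frac18\sum_{e<e'}\log(e'-e)$, comparison with \eqref{main} completes the step.

\medskip\noindent\emph{Step 2: $\omega(1)-\omega(0)=\partial_t\cW$.} The jump matrices of $\Phi_\lambda$ do not depend on $t$ or $\lambda$. Hence $U=\dot\Phi_\lambda\Phi_\lambda^{-1}$ and $W=\partial_\lambda\Phi_\lambda\Phi_\lambda^{-1}$ are analytic off the $x_j$, and both are $\cO(z^{-1})$ at infinity. The operator $\partial_t-v_j\partial_z$ annihilates functions of $f_j$. So \eqref{Philambda} gives, in $\cD_j$,
\[
U-v_jA_\lambda=C_j:=(\dot\cE_j-v_j\cE_j')\cE_j^{-1},\qquad W=\cE_jM_j(f_j)\cE_j^{-1}+\text{analytic},
\]
and $C_j$ is analytic. We have $\partial_\lambda A_\lambda=W'+[W,A_\lambda]$, and the residues of $\tr(UW')$ sum to zero. Therefore
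\begin{align*}
\partial_\lambda\omega&=-\sum_j\Res_{x_j}v_j\tr(A_\lambda W')=\sum_j\Res_{x_j}\tr(C_jW')\\
&=-\sum_j\Res_{x_j}\tr(C_j'W)=-\sum_j\Res_{x_j}\tr\big(\cE_j^{-1}C_j'\cE_j\,M_j(f_j)\big).
\end{align*}
On the other hand, the residue in \eqref{W} is that of the one-form $\tr(\cE_j^{-1}d\cE_j\,M_j)$, and we may compute it in the variable $\zeta=f_j(z)$. At fixed $\zeta$, the $t$-derivative of $M_j$ is zero and that of $\cE_j$ is $C_j\cE_j$. Hence
\[
\partial_t\Res_{x_j}\tr\big(\cE_j^{-1}\cE_j'M_j(f_j)\big)=\Res_{x_j}\tr\big(\cE_j^{-1}C_j'\cE_j\,M_j(f_j)\big).
\]
Integrating over $\lambda$ completes the step.

\medskip\noindent\emph{Step 3: $\partial_t\log F=\omega(1)+\cO(r^{-K})$.} Since $\tr A^2$ has only simple poles, \eqref{dx} and \eqref{v} give
$\partial_t\log F=-\frac12\sum_j\Res_{x_j}v_j\tr A^2$.
We compare $\tr A^2$ and $\tr A_1^2$ on the circles around the $x_j$ of half the radius. They are the traces of the squares of
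\begin{equation}\label{two}
(RE_j)^{-1}(RE_j)'+f_j'\,(\Psi_j'\Psi_j^{-1})(f_j)\qquad\text{and}\qquad(R_1E_j)^{-1}(R_1E_j)'+f_j'\,(\widetilde\Psi_j'\widetilde\Psi_j^{-1})(f_j),
\end{equation}
where $\widetilde\Psi_j=e^{M_j}\Psi_j^0$. By \eqref{M} and \eqref{Ehat}, the jumps of $R$ and $R_1$ differ by $\cO(r^{-K-4})$. So $R-R_1$ and $R'-R_1'$ are $\cO(r^{-K-4})$ on these circles. Moreover, $E_j^{\pm1}$ and $E_j'$ are $\cO(r^{1/2})$, $f_j'=\cO(f_j)$, and $(\Psi_j^0)'(\Psi_j^0)^{-1}=\cO(1)$. Hence both matrices in \eqref{two} are $\cO(r^2)$ and their difference is $\cO(r^{-K-3})$. This proves the claim.
\end{proof}

\subsection{Integration of the differential identity}

The functions $F$, $\cF$ and $\cW$ depend on $(r,\vec x)$ only through $r\vec x$. For $\cW$, this follows by rescaling $z$. For $\cF$, the substitution $\vec x\mapsto c\vec x$ multiplies $\gamma$, $\phi_\alpha$ and $q(e)$ by $c^2$, $c$ and $c^N$. It also adds $\log c$ to all entries of $B$ except the $B_{\alpha\alpha}$ with $\alpha>N$. Since $\sum\beta_\alpha=0$, the effect on \eqref{main} is that of $r\mapsto cr$.

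Proposition \ref{prop:main} therefore gives $\partial_r\Delta=r^{-1}\sum_jx_j\partial_{x_j}\Delta=\cO(r^{-K-1})$. Consequently,
\begin{equation}\label{C}
\Delta=C+\cO(r^{-K}),\qquad C=\lim_{r\to\infty}\log\frac{F(r\vec x,\vec s)}{\cF(r,\beta)},
\end{equation}
where we used $\cW=\cO(r^{-1})$. The set $\{x_0<\dots<x_m\}$ is connected, so Proposition \ref{prop:main} also shows that $C=C(\vec s)$ does not depend on $\vec x$. It remains to prove that $C=0$.

\subsection{Dependence of the constant on $\vec s$}

\begin{lemma}\label{lem:s}
$C(\vec s)$ does not depend on the values of the positive $s_k$.
\end{lemma}

\begin{proof}
Let $s_k>0$. The singularities of $\st$ are logarithmic. So in \eqref{ds} we may integrate $\st_\pm$ along a path in $\pm\Im z>0$ that avoids the lenses and follows $f_j^{-1}(i\R)$ in $\cD_j$, $j=k-1,k$. Let
\[
\st^{(\infty)}=\tr\big((\Phi^{(\infty)})^{-1}(\Phi^{(\infty)})'\sigma_3\big)=\frac d{dz}\Big(2h+\frac1{\pi i}\sum_l\Theta_l\ell_l\Big),
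\]
where we used \eqref{T}. Outside the disks, $\st-\st^{(\infty)}=\tr(R^{-1}R'P\sigma_3P^{-1})=\cO(r^{-1})$. In $\cD_j$,
\begin{equation}\label{tlocal}
\st-\st^{(\infty)}=f_j'\,\st_j(f_j)+\tr\big(\widehat E_j'\widehat E_j^{-1}(\Pi-P\sigma_3P^{-1})\big)+\tr(R^{-1}R'\,\Pi),
\end{equation}
where
\[
\st_j=\tr\big((\Psi_j^{-1}\Psi_j'-(\Psi_j^0)^{-1}(\Psi_j^0)')\sigma_3\big),\qquad\Pi=E_j\,(\Psi_j\sigma_3\Psi_j^{-1})(f_j)\,E_j^{-1}.
\]

We claim that $\Pi=\cO(|z-x_j|^{-1/2})$ on the paths, uniformly in $r$. Where $|f_j|\le1$, (M1) gives $\Psi_j\sigma_3\Psi_j^{-1}=\cO(|\zeta|^{-1/2})$, and the claim follows from \eqref{Ehat}. Where $|f_j|\ge1$, (M2) shows that $\Psi_j\sigma_3\Psi_j^{-1}$ is bounded at a jump point, and equals $|\zeta|^{\eta_j\sigma_3/2}\cO(1)|\zeta|^{-\eta_j\sigma_3/2}$ at an endpoint. Again \eqref{Ehat} gives the claim. Also, $\Pi-P\sigma_3P^{-1}=\cO(r^{-1})$ away from $x_j$. By dominated convergence and \eqref{R}, the last two terms of \eqref{tlocal} integrate to $o(1)$.

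By (M2), $\st_j=\cO(|\zeta|^{-3/2})$ at infinity. At $0$, $\st_j$ is integrable, except for a term $-2\beta_\alpha/\zeta$ at a jump point, which cancels the pole of $\st^{(\infty)}$. Cut the paths at the conjugate points $z_\pm=f_j^{-1}(\pm i\epsilon)$. If $x_j\in J_\alpha$, the average of the primitive of $\st^{(\infty)}$ at $z_+$ and $z_-$ is
\[
2ir\phi_\alpha+2(B\beta)_\alpha+\frac1{\pi i}\sum_l\Theta_lB_{l\alpha}+\mathbf 1_{\alpha>N}\,2\beta_\alpha\log\frac\epsilon{r\phi'(y_\alpha)}+o(1),\qquad\epsilon\to0.
\]
Regard the $\beta_\alpha$ in \eqref{main} as independent variables. Then this expression is $\partial_{\beta_\alpha}\log\cF+o(1)$ at an endpoint. At a jump point there is the additional term $2\beta_\alpha\log(2\epsilon)-\partial_{\beta_\alpha}\log(G(1+\beta_\alpha)G(1-\beta_\alpha))$. Let $\chi_j$ be the limit, as $\epsilon\to0$, of this additional term (zero at an endpoint) minus $\frac12\sum_\pm\int_{\pm i\epsilon}^{\pm i\infty}\st_j\,d\zeta$.

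If $x_k\in J_\alpha$ and $x_{k-1}\in J_{\alpha'}$, then $2\pi i\,s_k\partial_{s_k}=\partial_{\beta_\alpha}-\partial_{\beta_{\alpha'}}$. So we have shown that
\[
2\pi i\,s_k\partial_{s_k}\log\frac F\cF=\chi_k-\chi_{k-1}+o(1),\qquad r\to\infty,
\]
locally uniformly in the positive parameters. Hence $2\pi i\,s_k\partial_{s_k}C=\chi_k-\chi_{k-1}$.

By (M3), $\chi_j$ equals an absolute constant $\chi_a$ at left endpoints, an absolute constant $\chi_b$ at right endpoints, and a fixed function $\chi(\beta_\alpha)$ at jump points. By Remark \ref{rem:one}, $C=0$ for $\vec s=(0,s_2)$ and for $\vec s=(s_1,0)$. These two cases give $\chi(\cdot)\equiv\chi_b$ and $\chi(\cdot)\equiv\chi_a$. So all the $\chi_j$ are equal in every configuration, and $\partial_{s_k}C=0$.
\end{proof}

\subsection{Separation of the gaps}

By Lemma \ref{lem:s}, we may take all positive $s_k$ equal to $1$. Then $\beta=0$, and the jump points can be deleted without changing $F$ or $\cF$. If $N=0$, then $F=\cF=1$ and $C=0$. Let $N\ge1$ and take $K=1$.

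\begin{lemma}\label{lem:sep}
Let $J_k=[kL-1,kL+1]$, $k=1,\dots,N$. There are $L_0$ and $r_0$ such that the bounds $\partial_t\Delta=\cO(r^{-1})$ and $\cW=\cO(r^{-1})$ hold uniformly for $L\ge L_0$, $r\ge r_0$. For fixed $r$,
\begin{equation}\label{Flimit}
\lim_{L\to\infty}\log\cF=N\Big(-\frac{r^2}2-\frac14\log r+c_0\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let the endpoints be $kL+\hat a_k$ and $kL+\hat b_k$, with $(\hat a_k,\hat b_k)$ near $(-1,1)$. Let the zeros of $q$ be $kL+\hat z_k$. For $|w|\le3$,
\[
\phi'(kL+w)=\frac{w-\hat z_k}{\sqrt{(w-\hat a_k)(w-\hat b_k)}}\prod_{l\ne k}\frac{1+\frac{w-\hat z_l}{(k-l)L}}{\sqrt{\big(1+\frac{w-\hat a_l}{(k-l)L}\big)\big(1+\frac{w-\hat b_l}{(k-l)L}\big)}}.
\]
The conditions \eqref{periods} on $\phi'$ are analytic in $1/L$. At $1/L=0$ they reduce to the nondegenerate system $\hat z_k=\frac12(\hat a_k+\hat b_k)$. By the implicit function theorem, the $\hat z_k$ are analytic in $(1/L,\hat a,\hat b)$. Hence the maps $f_j/r^2$, written in the variable $w$, are analytic in the same parameters up to and including $1/L=0$. So they are uniformly conformal on disks of fixed radius, and the $v_j$ are uniformly bounded.

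Next let $P_k$ solve the RH problem for $P$ with the single gap $J_k$. It is \eqref{P0} for that gap, conjugated by the unitary matrix $e^{\pi i\nu_k\sigma_3}$. The function equal to $PP_k^{-1}$ in $|z-kL|<L/3$, and to $P$ outside these $N$ disks, has jumps $I+\cO(L^{-1})$ on their boundaries and no others. Rescaling by $L$ shows that it is $I+\cO(L^{-1})$. Thus $P$ is bounded outside the $\cD_j$, uniformly in $L$ and $\nu\in\R^N$. By the maximum principle, the $\widehat E_j^{\pm1}$ are uniformly bounded too.

Finally, choose the lens boundaries to be uniformly Lipschitz curves on which $|\Im z|\ge c\min_j|z-x_j|$. Then the Cauchy operators are uniformly bounded, and the jumps of $R$ on the lenses are uniformly exponentially small in $L^1\cap L^\infty$. These are the only bounds used for the estimates in Lemma \ref{lem:W} and Proposition \ref{prop:main}, so the first claim follows.

As $L\to\infty$, we have $\Im\phi_+(kL+w)\to\sqrt{1-w^2}$. Hence $\gamma\to N/2$ by Lemma \ref{lem:basic}(a). Since $\hat z_k\to0$, the numerator and the denominator of the last fraction in \eqref{main} are both asymptotic to $\prod_{k<l}((l-k)L)^{1/2}$. The flux of $\nabla\sum_ln_l\Re\ell_l$ through $|z-kL|=\rho$ is $2\pi n_k$ for $2<\rho<L/3$. So Lemma \ref{lem:basic}(c) and the Cauchy--Schwarz inequality give $\sum n_kB_{kl}n_l\le-|n|^2\log(L/6)$ when $\sum n_k=0$. Thus $\theta\to1$ uniformly on $\R^N$, and \eqref{Flimit} follows.
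\end{proof}

Let $\Delta(r,X)$ be the value of $\Delta$ when the rescaled gaps $rJ_k$ are $[kX-r,kX+r]$. This is the setting of Lemma \ref{lem:sep} with $L=X/r$. For fixed $X$ and $r_0\le r\le X/L_0$,
\[
\partial_r\Delta(r,X)=\frac1r\sum_k(\partial_{b_k}-\partial_{a_k})\Delta=\cO(r^{-2}).
\]
Hence $\Delta(X/L_0,X)=\Delta(r,X)+\cO(r^{-1})$, uniformly in $X$.

Let $X\to\infty$ with $r$ fixed. The left side tends to $C$, by \eqref{C} for the fixed configuration $L=L_0$. On the right side, the sine kernel between different gaps is $\cO(X^{-1})$. By dominated convergence in the Fredholm series, $F\to F((-r,r),0)^N$. Now \eqref{dyson} and Lemma \ref{lem:sep} give $C=\cO(r^{-1})$. Since $r$ is arbitrary, $C=0$. This proves Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:proof2}

For $\beta\in\cH$, write $\xi=\Re\beta'$ and
\[
\mathcal A(\beta)=e^{-\gamma r^2+2ir\beta\cdot\vec\phi}\,r^{-N/4-\beta'\cdot\beta'},\qquad\cG(\beta)=\frac{F(r\vec x,\vec s)}{\mathcal A(\beta)}.
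\]
Then $\cG$ is entire on $\cH$. All estimates below are locally uniform in $\beta$. We use three properties of $\cG$.

First, by Theorem \ref{thm1} and Lemma \ref{lem:W}, there are admissible sums $g_l$, with modes $g_{l,n}$, such that for every $k$
\begin{equation}\label{G1}
\cG=\sum_{l<k}r^{-l}g_l+\cO(r^{-k})\qquad\text{if }\Re\beta=0.
\end{equation}
Here $g_0=g_{0,0}=\cF/\mathcal A$. Both $g_{0,0}$ and $g_{1,0}=g_0c_{1,0}$ are entire in $\beta$ and bounded in $r$.

Second, \eqref{F} implies $|F(r\vec x,\vec s)|\le F(r\vec x,\vec s_{\rm abs})$, and $\vec s_{\rm abs}$ corresponds to $i\Im\beta$. By Theorem \ref{thm1},
\begin{equation}\label{G2}
F(r\vec x,\vec s_{\rm abs})\asymp|\mathcal A(\beta)|\,r^{|\xi|^2},\qquad\text{and so}\qquad\cG(\beta)=\cO(r^{|\xi|^2}).
\end{equation}

Third, $\vec s$ is unchanged under $\beta\mapsto\beta+n$ for $n\in\Lambda$. Hence
\begin{equation}\label{G3}
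\cG(\beta)=e^{2irn\cdot\vec\phi}\,r^{-|n'|^2-2n'\cdot\beta'}\,\cG(\beta+n).
\end{equation}

We also use almost periodicity: a continuous function of $r\vec\phi\in\mathbb T$ that tends to $0$ as $r\to\infty$ is zero for all $r$. We say that a mode \emph{vanishes} if it is identically zero in $\beta$ at $\vartheta=r\vec\phi$ for every $r$.

\subsection{Extension of the expansion to complex $\beta$}

Let $\cH_\R=\cH\cap\R^d$. We need a form of the three lines theorem.

\begin{lemma}\label{lem:three}
Let $H_r$ be entire functions on $\cH$, and let $b$ be continuous on $\cH_\R$. Suppose that $H_r=\cO(r^{b(\Re\beta)})$ locally uniformly on $\cH$, and $H_r=\cO(r^{-k})$ locally uniformly on $i\cH_\R$. Then, for $\tau\in(0,1]$ and $\epsilon>0$,
\[
H_r(\tau x+iy)=\cO\big(r^{-(1-\tau)k+\tau b(x)+\epsilon}\big),
\]
locally uniformly in $x,y\in\cH_\R$.
\end{lemma}

\begin{proof}
Consider $H_r(wx+iy)\,r^{(1-w)k-wb(x)+\epsilon w^2}$ on the rectangle $0\le\Re w\le1$, $|\Im w|\le\rho$. It is $\cO(r^\epsilon)$ on the vertical sides. On the horizontal sides it is $\cO(r^{c-\epsilon\rho^2})$, where the exponent $c$ does not depend on $\rho$. Fix $\rho$ large and apply the maximum principle at $w=\tau$.
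\end{proof}

\begin{lemma}\label{lem:ext}
The mode $g_{k,n}$ vanishes whenever $|n'|^2>k$. Moreover, for each $k\ge1$ and all large $p$,
\begin{equation}\label{Hk}
H^{(k)}:=Z^p\Big(\cG-\sum_{l<k}r^{-l}g_l\Big)=\cO\big(r^{-k+\sqrt k(1+|\xi|^2)+1}\big)\qquad\text{on }\cH.
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds for $k=0$. Assume it for all $l<k$, and take $p$ so large that $H^{(k)}$ and $H^{(k+1)}$ are entire. If $|n'|^2\le l$, then $-l-2n'\cdot\xi\le|\xi|^2$. By \eqref{G2}, it follows that $H^{(k)}=\cO(r^{|\xi|^2})$. With \eqref{G1}, Lemma \ref{lem:three} applies to $H^{(k)}$ with $b(x)=|x'|^2$. The choice $\tau=k^{-1/2}$ gives \eqref{Hk}.

Among the nonvanishing modes of $g_k$, if there are any, choose one with $|n'|$ maximal. Suppose that $|n'|^2>k$. Take $x=-\sqrt k\,n/|n'|$ and $\beta=\tau x+iy$. Lemma \ref{lem:three} gives $H^{(k)}(\beta)=\cO(r^{-k+2\tau k+\epsilon})$. The lemma also applies to $H^{(k+1)}$, with $k+1$ in place of $k$ and some other continuous $b$. It gives $H^{(k+1)}(\beta)=\cO(r^{-k})$ if $\tau>0$ is small enough, independently of $y$. Hence
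\[
Z^pg_k=r^k\big(H^{(k)}-H^{(k+1)}\big)=\cO(r^{2\tau k+\epsilon}).
\]
In $g_k$, the chosen mode is multiplied by a power of $r$ of modulus $r^{2\tau\sqrt k|n'|}$. This exponent is strictly larger than that of every other nonvanishing mode, by maximality of $|n'|$. It also exceeds $2\tau k+\epsilon$ for small $\epsilon$. So $(Z^pg_{k,n})(\beta,r\vec\phi)\to0$, and by almost periodicity it is zero for all $r$. This holds for all $y\in\cH_\R$, hence for all $\beta\in\cH$ by analyticity. The mode vanishes, which is a contradiction.
\end{proof}

On compact sets, the exponent in \eqref{Hk} tends to $-\infty$ as $k\to\infty$. So, after multiplication by a power of $Z$, the expansion \eqref{G1} holds to any order on all of $\cH$.

\subsection{Identification of the terms}

Fix $n\in\Lambda$ and $l\ge0$. Take $\beta$ such that $2\tilde n'\cdot\xi\notin\Z$ for all $\tilde n\in\Lambda\setminus\{0\}$; such $\beta$ are dense. Multiply \eqref{G3} by a high power of $Z(\beta,\vartheta)Z(\beta+n,\vartheta)$, and insert \eqref{Hk} on both sides. Up to an arbitrarily small power of $r$, each side becomes a finite sum of powers $r^{-k-2\tilde n'\cdot\beta'}$, with $k\in\Z$ and $\tilde n\in\Lambda$, with almost periodic coefficients. These powers have distinct moduli. Starting from the largest, almost periodicity shows that the coefficients on the two sides agree. The terms with $\tilde n=n$ give
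\begin{equation}\label{shift}
g_{|n'|^2+l,\,n}(\beta,r\vec\phi)=e^{2irn\cdot\vec\phi}\,g_{l,0}(\beta+n,r\vec\phi).
\end{equation}
By density, this is an identity of meromorphic functions of $\beta$. (Periodicity relations of this kind were conjectured for nonvanishing symbols in \cite{Koz,IAC}.)

By Lemma \ref{lem:ext}, the terms of the expansion of $\cG$ are
\[
T_{l,n}=r^{-|n'|^2-l-2n'\cdot\beta'}g_{|n'|^2+l,\,n},\qquad l\ge0,\ n\in\Lambda.
\]
The power of $r$ in $T_{l,n}$ has modulus $r^{|\xi|^2-|\xi+n'|^2-l}$. By \eqref{shift}, $T_{0,n}=\cF(r,\beta+n)/\mathcal A(\beta)$, and the modes in $T_{0,n}$ and $T_{1,n}$ are entire in $\beta$ and bounded in $r$.

Work in a bounded neighborhood of the given compact set. Let $\Lambda_0\subset\Lambda$ be a finite set containing every $n$ for which $|\xi+n'|^2<\mu(\beta)+2$ somewhere in that neighborhood. Then
\[
D=\cG-\sum_{n\in\Lambda_0}(T_{0,n}+T_{1,n})
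\]
is entire, and \eqref{Hk} with large $k$ gives $Z^pD=\cO(r^{|\xi|^2-\mu(\beta)-2})$.

It remains to remove the factor $Z^p$. The subharmonic functions $\log|Z(\cdot,\vartheta)|$ are locally bounded above, and bounded below at $\beta=0$, uniformly in $\vartheta$. By the sub-mean value inequality on balls centered at $0$, they are bounded in $L^1_{\rm loc}(\cH)$. Now apply the sub-mean value inequality to $\log|D|=\log|Z^pD|-p\log|Z|$. Use balls of a fixed radius, so small that $|\xi|^2-\mu(\beta)$ varies by less than $1$ on each. We obtain
\[
D=\cO(r^{|\xi|^2-\mu(\beta)-1}).
\]
The terms $T_{1,n}$ obey the same bound, and so do the $T_{0,n}$ with $|\xi+n'|^2\ge\mu(\beta)+1$. Multiplying by $\mathcal A(\beta)$ and using \eqref{G2}, we arrive at \eqref{eq:thm2}. \qed

\appendix
\section{Model RH problems}\label{app}

Let $\Phi_{\rm HG}$ be the confluent hypergeometric model solution of \cite{IK}, and $\Phi_{\rm Be}$ the Bessel model solution of \cite{KMVV}. We normalize both as in \cite[Appendix A]{C}, where their jumps and explicit formulas are listed. They are $\cO(\log z)$ at $0$. At infinity they have the differentiable expansions
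\begin{align*}
\Phi_{\rm HG}(z;\beta)&\sim\Big(I+\sum_{k\ge1}\frac{\Phi_{{\rm HG},k}}{z^k}\Big)z^{-\beta\sigma_3}e^{-\frac z2\sigma_3}\times\begin{cases}e^{\pi i\beta\sigma_3},&\frac\pi2<\arg z<\frac{3\pi}2,\\ \sigma,&|\arg z|<\frac\pi2,\end{cases}\\
\Phi_{\rm Be}(z)&\sim(2\pi z^{1/2})^{-\sigma_3/2}\,\Omega\,\Big(I+\sum_{k\ge1}\frac{\Phi_{{\rm Be},k}}{z^{k/2}}\Big)e^{2z^{1/2}\sigma_3}.
\end{align*}
By the asymptotic series of the Whittaker function, the diagonal entries of $\Phi_{{\rm HG},k}$ are polynomials in $\beta$. The other two entries are polynomials times $\Gamma(1\mp\beta)/\Gamma(\pm\beta)$. The diagonal part of $\Phi_{{\rm HG},1}$ is $-\beta^2\sigma_3$.

For $x_j=y_\alpha$, $b_k$, $a_k$ respectively, take
\[
\Phi_{\rm HG}(2i\zeta;\beta_\alpha)(s_js_{j+1})^{-\sigma_3/4},\qquad\sigma_3\Phi_{\rm Be}(-\zeta/4)\sigma_3\,s_{j+1}^{-\sigma_3/2},\qquad\Phi_{\rm Be}(\zeta/4)\,s_j^{-\sigma_3/2}.
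\]
Multiply on the right by $\sigma^{-1}$ for $\Im\zeta>0$ and by $-I$ for $\Im\zeta<0$. The result has the jumps \eqref{Sjumps}. By the expansions above, its product with $(\Psi_j^0)^{-1}$ tends to a constant invertible matrix as $\zeta\to\infty$. This matrix is $\sigma^{-1}2^{\beta_\alpha\sigma_3}$ in the first case, and an absolute constant in the other two. We define $\Psi_j$ by multiplying on the left by its inverse.

In the Bessel cases, $Q_j$ has no jump on $\R$ and has exponentially small jumps on the other rays. So its expansion contains only integer powers of $\zeta$. Properties (M1)--(M3) follow.

\begin{thebibliography}{99}
\bibitem{BT} E.L. Basor and C.A. Tracy, The Fisher--Hartwig conjecture and generalizations, \emph{Physica A} \textbf{177} (1991), 167--173.
\bibitem{BW} E. Basor and H. Widom, Toeplitz and Wiener--Hopf determinants with piecewise continuous symbols, \emph{J. Funct. Anal.} \textbf{50} (1983), 387--413.
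\bibitem{B} M. Bertola, The dependence on the monodromy data of the isomonodromic tau function, \emph{Comm. Math. Phys.} \textbf{294} (2010), 539--579.
\bibitem{BCL} E. Blackstone, C. Charlier and J. Lenells, The Bessel kernel determinant on large intervals and Birkhoff's ergodic theorem, arXiv:2101.09216.
\bibitem{BG} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the multi-cut regime, \emph{Forum Math. Sigma} \textbf{12} (2024).
\bibitem{BDIK} T. Bothner, P. Deift, A. Its and I. Krasovsky, On the asymptotic behavior of a log gas in the bulk scaling limit in the presence of a varying external potential I, \emph{Comm. Math. Phys.} \textbf{337} (2015), 1397--1463.
\bibitem{BSW} A. B\"ottcher, B. Silbermann and H. Widom, A continuous analogue of the Fisher--Hartwig formula for piecewise continuous symbols, \emph{J. Funct. Anal.} \textbf{122} (1994), 222--246.
\bibitem{C} C. Charlier, Large gap asymptotics for the generating function of the sine point process, \emph{Proc. Lond. Math. Soc.} \textbf{123} (2021), 103--152; arXiv:1906.11079.
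\bibitem{CFWW} C. Charlier, B. Fahs, C. Webb and M.D. Wong, Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher--Hartwig singularities, arXiv:2111.08395.
\bibitem{DIKapZ} P. Deift, A. Its, A. Kapaev and X. Zhou, On the algebro-geometric integration of the Schlesinger equations, \emph{Comm. Math. Phys.} \textbf{203} (1999), 613--633.
\bibitem{DIK} P. Deift, A. Its and I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher--Hartwig singularities, \emph{Ann. of Math.} \textbf{174} (2011), 1243--1299.
\bibitem{DIKZ} P. Deift, A. Its, I. Krasovsky and X. Zhou, The Widom--Dyson constant for the gap probability in random matrix theory, \emph{J. Comput. Appl. Math.} \textbf{202} (2007), 26--47.
\bibitem{DIZ} P. Deift, A. Its and X. Zhou, A Riemann--Hilbert approach to asymptotic problems arising in the theory of random matrix models, and also in the theory of integrable statistical mechanics, \emph{Ann. of Math.} \textbf{146} (1997), 149--235.
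\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K.T.-R. McLaughlin, S. Venakides and X. Zhou, Strong asymptotics of orthogonal polynomials with respect to exponential weights, \emph{Comm. Pure Appl. Math.} \textbf{52} (1999), 1491--1552.
\bibitem{Dyson} F.J. Dyson, Fredholm determinants and inverse scattering problems, \emph{Comm. Math. Phys.} \textbf{47} (1976), 171--183.
\bibitem{E} T. Ehrhardt, Dyson's constant in the asymptotics of the Fredholm determinant of the sine kernel, \emph{Comm. Math. Phys.} \textbf{262} (2006), 317--341.
\bibitem{FK} B. Fahs and I. Krasovsky, Sine-kernel determinant on two large intervals, \emph{Comm. Pure Appl. Math.} \textbf{77} (2024); arXiv:2003.08136.
\bibitem{IIKS} A. Its, A.G. Izergin, V.E. Korepin and N.A. Slavnov, Differential equations for quantum correlation functions, \emph{Internat. J. Modern Phys. B} \textbf{4} (1990), 1003--1037.
\bibitem{IK} A. Its and I. Krasovsky, Hankel determinant and orthogonal polynomials for the Gaussian weight with a jump, \emph{Contemp. Math.} \textbf{458} (2008), 215--248.
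\bibitem{IAC} D.A. Ivanov, A.G. Abanov and V.V. Cheianov, Counting free fermions on a line: a Fisher--Hartwig asymptotic expansion for the Toeplitz determinant in the double-scaling limit, arXiv:1112.2530.
\bibitem{JMMS} M. Jimbo, T. Miwa, Y. M\^ori and M. Sato, Density matrix of an impenetrable Bose gas and the fifth Painlev\'e transcendent, \emph{Phys. D} \textbf{1} (1980), 80--158.
\bibitem{KK} A.V. Kitaev and D.A. Korotkin, On solutions of the Schlesinger equations in terms of $\Theta$-functions, \emph{Int. Math. Res. Not.} \textbf{1998}, 877--905.
\bibitem{Koz} K.K. Kozlowski, Truncated Wiener--Hopf operators with Fisher--Hartwig singularities, arXiv:0805.3902.
\bibitem{K} I. Krasovsky, Gap probability in the spectrum of random matrices and asymptotics of polynomials orthogonal on an arc of the unit circle, \emph{Int. Math. Res. Not.} \textbf{2004}, 1249--1272.
\bibitem{KMVV} A.B.J. Kuijlaars, K.T.-R. McLaughlin, W. Van Assche and M. Vanlessen, The Riemann--Hilbert approach to strong asymptotics for orthogonal polynomials on $[-1,1]$, \emph{Adv. Math.} \textbf{188} (2004), 337--398.
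\bibitem{W} H. Widom, Asymptotics for the Fredholm determinant of the sine kernel on a union of intervals, \emph{Comm. Math. Phys.} \textbf{171} (1995), 159--180.
\bibitem{XZZ} T. Xu, L. Zhang and Z. Zhao, Confluent hypergeometric kernel determinant on multiple large intervals, arXiv:2508.10463.
\end{thebibliography}
\end{document}
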